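\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\Hyp{\operatorname{Hyp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Decomposing random hypergraphs into loose Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H^k_{n,p}$ be the binomial random $k$-uniform hypergraph, with edge set $E$. Ferber, Luh, Montealegre and Nguyen proved that if $(k-1)\mid n$ and $p\ge\log^{2k+2}n/n^{k-1}$, then with high probability all but $o(|E|)$ edges can be packed into loose Hamilton cycles.

We remove both the extra logarithms and the error term. For $p\ge C\log n/n^{k-1}$, with high probability there are $\lfloor(k-1)|E|/n\rfloor$ edge-disjoint loose Hamilton cycles. This number is the largest possible, and the range of $p$ is optimal up to the constant $C$. We also prove the conjecture of the same authors on packing Hamilton cycles whose consecutive edges share $\ell\ge2$ vertices.
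\end{abstract}
\maketitle

\section{Introduction}

Fix $k\ge3$. In the random hypergraph $H^k_{n,p}$, each $k$-subset of $[n]$ is an edge with probability $p$, independently of the others. Let $1\le\ell<k$ and $(k-\ell)\mid n$. A \emph{type-$\ell$ Hamilton cycle} is obtained by placing the vertices on a circle and taking as edges $n/(k-\ell)$ intervals of length $k$, each starting $k-\ell$ places after the previous one. It is \emph{loose} if $\ell=1$. We write whp for ``with probability tending to one as $n\to\infty$''.

The packing problem asks how many edge-disjoint Hamilton cycles a random hypergraph contains. For random graphs the answer is known exactly: whp it is half the minimum degree, rounded down \cite{KKO,KS,KOapp}.

For hypergraphs, the appearance of one cycle is well understood. The threshold for a loose Hamilton cycle has order $\log n/n^{k-1}$ \cite{F,DF,DFLS,FKNP}. Frieze and P\'erez-Gim\'enez \cite{FP1} found the sharp threshold, and Le\'on and Liu \cite{LL} the hitting time. For $\ell\ge2$ the threshold has order $n^{-(k-\ell)}$, and its constant is known \cite{NS}.

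The known packing results are approximate. Frieze and Krivelevich \cite{FK} packed almost all edges when $\ell\le k/2$ and $p\gg\log^2n/n$. Bal and Frieze \cite{BF} treated $\ell>k/2$ in much denser hypergraphs. For loose cycles, the best previous result that we know of is that of Ferber, Luh, Montealegre and Nguyen \cite{FLMN}, who packed all but an $o(1)$ fraction of the edges when $p\ge\log^{2k+2}n/n^{k-1}$. Our main result gives the exact packing number, starting a constant factor above the threshold for one cycle.

\begin{theorem}\label{main}
For every $k\ge3$ there is a constant $C$ with the following property. If $(k-1)\mid n$ and $C\log n/n^{k-1}\le p\le1$, then whp $H^k_{n,p}$ contains
\[
\left\lfloor\frac{|E(H^k_{n,p})|}{n/(k-1)}\right\rfloor
\]
edge-disjoint loose Hamilton cycles.
\end{theorem}

\begin{remark}
A loose Hamilton cycle has $n/(k-1)$ edges, so no larger packing exists. The bound on $p$ is optimal up to the value of $C$, because for small $C$ there are isolated vertices whp.
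\end{remark}

We deduce Theorem \ref{main} from a statement in which no edge is left over.

\begin{theorem}\label{decomp}
For every $k\ge3$ there is a constant $C$ with the following property. Let $(k-1)\mid n$, and let $t\ge C\log n$ be an integer with $tn/(k-1)\le\binom nk$. Then whp a uniformly random $k$-uniform hypergraph on $[n]$ with $tn/(k-1)$ edges decomposes into $t$ loose Hamilton cycles.
\end{theorem}

In particular, a large complete $k$-uniform hypergraph decomposes into loose Hamilton cycles whenever the divisibility conditions permit. This is the case $\ell=1$ of a conjecture in the survey of K\"uhn and Osthus \cite{KO}.

It was conjectured in \cite{FLMN} that for $\ell\ge2$ an approximate packing exists once $p$ exceeds the threshold by a polylogarithmic factor. We prove this as well.

\begin{theorem}\label{ell}
Let $k>\ell\ge2$ and $(k-\ell)\mid n$. If $p\gg\log^{k-\ell+2}n/n^{k-\ell}$, then whp $H^k_{n,p}$ contains $(1-o(1))\frac{\binom nkp}{n/(k-\ell)}$ edge-disjoint type-$\ell$ Hamilton cycles.
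\end{theorem}

We use the online sprinkling method of Ferber and Vu \cite{FV} and, as in \cite{FLMN}, build most of each cycle greedily before closing it. Theorem \ref{main} needs two further ingredients. The first closes a cycle on $N$ remaining vertices after exposing only $O(N)$ edges. The second shows that a bounded number of random cycles can absorb a sparse leftover with probability bounded away from zero.

Both ingredients are second moment arguments in configuration models, in the tradition of Cooper, Frieze, Molloy and Reed \cite{CFMR}. The closest result to the second that we know of is the contiguity of random regular hypergraphs with unions of perfect matchings, due to Frieze and P\'erez-Gim\'enez \cite{FP2}. We also adapt an argument of Devlin and Kahn \cite{DK} on fractional matchings, and use a permanent inequality of Bristiel and Caputo \cite{BC}. For Theorem \ref{ell} we close all the cycles at once using the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}. That theorem is used in a similar way to complete many matchings in \cite{CFSS}.

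We do not obtain the optimal range of $p$ for $\ell\ge2$. For loose cycles, our proof leaves open a window of constant width above the threshold, in which the minimum degree can be the obstruction.

\begin{problem}
Is it true for every $p$ that whp $H=H^k_{n,p}$ contains $\min\{\delta(H),\lfloor(k-1)|E(H)|/n\rfloor\}$ edge-disjoint loose Hamilton cycles?
\end{problem}

\section{Proof of Theorems \ref{main} and \ref{decomp}}

\subsection{Outline}
In this section $m=n/(k-1)$, and hypergraphs may have repeated edges, which we regard as distinct. The letter $K$ denotes constants that depend only on $k$ and may change from line to line. We write $(n)_j=n(n-1)\cdots(n-j+1)$.

A \emph{bundle} is the following random union of $k-1$ loose Hamilton cycles. Choose a uniformly random partition of $[n]$ into classes $V_1,\dots,V_{k-1}$ of size $m$, with indices modulo $k-1$. For each $i$, choose independent uniformly random bijections $\phi_{i,j}:V_i\to V_{i+j-1}$, $2\le j\le k$, with $\phi_{i,k}$ conditioned to be a cyclic permutation of $V_i$. The $i$th cycle has the edges
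\[
(x,\phi_{i,2}(x),\dots,\phi_{i,k}(x)),\qquad x\in V_i .
\]
A bundle has $n$ edges, and every vertex appears in it exactly once in each of the $k$ positions.

We first show that almost all of the random hypergraph can be split into independent bundles. We then cut the remaining edges into sparse pieces and absorb each piece into a group of bundles. These two steps rest on the next two lemmas, which are proved in Sections \ref{sec:close} and \ref{sec:absorb}.

Let $A_1,\dots,A_k$ be disjoint sets of size $N$, and call the elements of $A_1\times\dots\times A_k$ \emph{tuples}. A perfect matching of tuples defines a bijection $\pi:A_1\to A_k$. Given a bijection $\gamma:A_k\to A_1$, call the matching \emph{$\gamma$-cyclic} if $\gamma\pi$ is a single cycle. A \emph{sampling scheme} draws tuples one at a time, each from a distribution $\mu$ that may depend on the past. The \emph{load} on a tuple $e$ is the sum of $\mu(e)$ over all draws.

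\begin{lemma}\label{close}
There are $C_0,\eta_0>0$, depending only on $k$, such that the following holds for all large $N$ and every $\gamma$. Some sampling scheme always puts load at most $C_0N^{1-k}$ on every tuple, and with probability at least $\eta_0$ the tuples it draws include a $\gamma$-cyclic perfect matching.
\end{lemma}

Summing the loads shows that such a scheme makes at most $C_0N$ draws.

\begin{lemma}\label{absorb}
There are $s_0,\eta_1>0$, depending only on $k$, such that the following holds for all large $n$. Let $L_0$ be a $k$-uniform hypergraph on $[n]$ with $m$ edges and maximum degree at most $3k$. With probability at least $\eta_1$, the union of $L_0$ and $s_0$ independent bundles decomposes into loose Hamilton cycles.
\end{lemma}

\subsection{The algorithm}\label{sec:alg}
Give every $e\in[n]^k$ its own Poisson process of rate one on $[0,\infty)$, and a pointer that starts at $0$. To draw from a distribution $\mu$, move the pointer of each $e$ at speed $\mu(e)$ until some pointer meets a point of its process, and output that $e$. The output has law $\mu$. The time taken is an independent exponential variable of mean one, and the processes beyond the pointers remain unexposed.

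Let $\alpha>0$ be a small constant and $N=\lceil\alpha m\rceil$. Each \emph{round} produces one bundle. It starts by choosing the random partition, and then does the following for $i=1,\dots,k-1$. Let $A_j$ be a copy of $V_{i+j-1}$, and identify tuples with elements of $[n]^k$. Thus $A_1$ and $A_k$ are two copies of $V_i$.

\medskip\noindent\textbf{Generating paths.}
Draw $m-N$ tuples. Each is uniform among the tuples that use no element of $A_1\cup\dots\cup A_k$ used before, and whose arc from the first entry to the last closes no directed cycle (or loop) in $V_i$. The arcs drawn split $V_i$ into $N$ paths, possibly trivial. Mapping the start of each path to its end gives a bijection $\gamma$ from the unused part of $A_k$ to the unused part of $A_1$.

\medskip\noindent\textbf{Closing the paths.}
Run the scheme of Lemma \ref{close} on the unused elements, repeating it until it succeeds. The $\gamma$-cyclic matching and the paths form the $i$th cycle.

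\medskip
We build each cycle after relabelling every class by a fresh uniformly random permutation. The rounds therefore produce independent bundles.

\subsection{Properties of the algorithm}

\begin{lemma}\label{embed}
For every $\eps\in(0,1)$ there is $C_1$ such that the following holds if $R\ge C_1\log n$ and $M\ge(1+\eps)Rn$. One can couple $R$ independent bundles with $M$ independent uniformly random $k$-sets so that, with probability $1-O(n^{-2k})$, the union of the bundles is contained in the sample as a multiset.
\end{lemma}

\begin{proof}
For small $\alpha$, the expected number of draws in a round is at most
\[
(k-1)(m+C_0N/\eta_0)\le(1+\eps/4)n .
\]
In one draw the pointers move a total expected distance of one. Fix $e$ with distinct entries, and let $Q$ be the distance moved by its pointer in one round. By symmetry, $\E Q\le(1+\eps/4)n/(n)_k$.

Let $\Lambda$ be the load on $e$ in the round. Generating the paths of one cycle contributes at most $m/(N^{k-1}(N-1))=O(n^{1-k})$ to $\Lambda$. Each attempt at closing also contributes $O(n^{1-k})$, and the number of attempts has a geometric tail. Hence $\E e^{2\lambda\Lambda}=O(1)$ for $\lambda=cn^{k-1}$ and a small constant $c>0$.

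An exponential variable $X$ of mean one satisfies $\E e^{uX}\le e^{2u}$ for $0\le u\le1/2$. Applying this to each draw gives $\E e^{\lambda Q-2\lambda\Lambda}\le1$, and so $\E e^{\lambda Q/2}=O(1)$ by Cauchy--Schwarz.

The rounds are independent. By Bernstein's inequality, the pointer of $e$ passes $q=(1+\eps/2)Rn/(n)_k$ in $R$ rounds with probability $e^{-\Omega(R)}\le n^{-3k}$. We take a union bound over $e$.

Now list the points of the processes of all $e$ with distinct entries in increasing order. The first $M$ points give independent uniform $k$-sets. Except with probability $e^{-\Omega(n)}$, they include all the points in $[0,q]$. Different edges of the bundles come from different points, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{decomp}]
Choose $\eps$ small in terms of $\eta_1/s_0$, and then $C$ large. Suppose first that $C\log n\le t\le3C\log n$, and take $tm$ independent uniform edges. Split them into two independent halves with $t_1m$ and $t_2m$ edges, where $|t_1-t_2|\le1$. Each statement below fails with probability $O(n^{-2k})$.

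By Lemma \ref{embed}, half $i$ contains $R_i=\lfloor(1-\eps)t_i/(k-1)\rfloor$ independent bundles. Its leftover has $j_im$ edges, where
\[
j_i=t_i-(k-1)R_i\in[\eps t_i,2\eps t_i].
\]
By Chernoff's bound, all degrees in half $i$ are at most $kt_i/(k-1)+\eps t_i$. Bundles are $k$-regular, so the leftover has maximum degree at most $kj_i/(k-1)+\eps t_i<3j_i$.

Apply the Hajnal--Szemer\'edi theorem \cite{HS} to the intersection graph of the leftover. It splits the leftover into $3kj_i$ matchings whose sizes differ by at most one. The number of larger matchings is a multiple of $j_i$. We can therefore combine them, $3k$ at a time, into $j_i$ \emph{pieces}, each with exactly $m$ edges and maximum degree at most $3k$.

Divide the bundles of each half into groups of $s_0$, setting aside fewer than $s_0$ bundles. The pieces of half $1$ are independent of the bundles of half $2$. By Lemma \ref{absorb} and Chernoff's bound, each of these pieces can be absorbed by at least $\eta_1R_2/(4s_0)>j_1$ groups of half $2$. Assign distinct groups to the pieces greedily, and do the same with the two halves exchanged. Every unassigned bundle is already a union of loose Hamilton cycles, so we have a decomposition.

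The $tm$ edges are distinct whp, since $(tm)^2=o(n^k)$. Conditioning on this proves Theorem \ref{decomp} for these $t$, with failure probability $O(n^{-2k})$.

For larger $t$, split the edges uniformly at random into at most $n^{k-1}$ parts, whose sizes are multiples of $m$ between $Cm\log n$ and $3Cm\log n$. Each part is a uniformly random hypergraph of its size, so a union bound completes the proof of Theorem \ref{decomp}.

For Theorem \ref{main}, increase $C$, condition on the number of edges, and delete fewer than $m$ random edges to make this number a multiple of $m$.
\end{proof}

\subsection{Tools for the second moment}
Put $\psi(x)=x\log x-x+1$. The ratio $\psi(x)/(x-1)^2$ is decreasing, so
\begin{equation}\label{psi}
\psi(x)\le(x-1)^2\le K\frac{z}{\log z}\,\psi(x)\qquad(0\le x\le2z,\ z\ge2).
\end{equation}

\medskip\noindent\textbf{(T1) Tables.}
Let $W,W'$ be sets of size $M$, and let $\sigma,\tau$ colour $W\cup W'$ with a bounded number $u$ of colours. Suppose that on each of $W$ and $W'$, the colour classes of $\sigma$ have sizes $y_i$ and those of $\tau$ have sizes $y'_j$, all of order $M$. The \emph{table} $T$ of $W$ counts its elements with each pair of colours.

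A uniformly random bijection $W\to W'$ can preserve both colourings only if $W'$ has the same table. In that case
\[
\frac{\P(\text{both are preserved})}{\P(\sigma\text{ is preserved})\,\P(\tau\text{ is preserved})}=\frac1{\Hyp(T)},
\qquad \Hyp(T)=\frac{\prod y_i!\prod y'_j!}{M!\prod T_{ij}!}.
\]
Let $(q_i)$ be a positive probability vector and $E_{ij}=Mq_iq_j$. Then
\begin{equation}\label{hyp}
\Hyp(T)\ge\Omega(M^{-(u-1)^2/2})\,e^{-D(T)},\qquad D(T)=\sum_{i,j}E_{ij}\,\psi(T_{ij}/E_{ij}).
\end{equation}
Indeed, Stirling's formula gives this with $M$ times the mutual information of $T/M$ in place of $D(T)$. Mutual information is at most the relative entropy with respect to any product distribution.

\medskip\noindent\textbf{(T2) Two cyclic permutations.}
Let $\pi,\pi'\in S_N$ differ at $u\ge1$ points, and let $\gamma\in S_N$ be uniform. Then
\[
\P(\gamma\pi\text{ and }\gamma\pi'\text{ are both cyclic})\le\frac4{Nu}.
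\]
To see this, let $c_1,c_2,\dots$ be the cycle lengths of $\pi^{-1}\pi'$. By the classical formula for the number of factorizations into two $N$-cycles \cite{Bo}, the probability equals
\[
\frac1N\int_0^1\prod_i\big((1-x)^{c_i}-(-x)^{c_i}\big)\,dx .
\]
(This is Frobenius's formula, to which only hook characters contribute.) A factor with $c_i=1$ equals one. Any other factor has absolute value at most $(x^2+(1-x)^2)^{c_i/2}\le e^{-c_ix(1-x)}$, and the bound follows.

\medskip\noindent\textbf{(T3) Euler tours.}
Take a directed multigraph in which every node has equal and positive in- and out-degree. At each node, match the incoming arcs to the outgoing arcs uniformly at random. By the BEST theorem \cite[Theorem 5.6.2]{St}, the probability of obtaining a single closed trail is the number of spanning arborescences with a given root, divided by the product of the out-degrees.

This is $\Omega(1/n)$ if there are boundedly many nodes and $O(n)$ arcs, and the pairs joined by $\Omega(n)$ arcs form a strongly connected digraph.

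\medskip\noindent\textbf{(T4) Permanents.}
Bristiel and Caputo \cite{BC} proved that a nonnegative $a\times a$ matrix with rows $R_i$ has permanent at most $\max\{1,a!/a^{a/q}\}\prod_i\|R_i\|_q$, for every $q\ge1$. Take $q=1/\theta$, where $\theta\in(0,1)$ is fixed and $a$ is large. For a uniform $\pi\in S_a$ and functions $f_i\ge0$, we get
\[
\E\prod_if_i(\pi(i))^\theta\le\prod_i\big(\E f_i(\pi(i))\big)^\theta .
\]

\medskip\noindent\textbf{(T5) Local estimates.}
We use two standard facts about sums of independent integer vectors of fixed dimension.

(a) Let $w_1,\dots,w_r$ be linearly independent. Suppose that for each $i$ there are $\Omega(n)$ summands that take two values differing by $w_i$, each with probability $\Omega(1)$. Then the sum takes any given value with probability $O(n^{-r/2})$. This follows by extracting fair coin flips from these summands and conditioning on everything else.

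(b) Suppose there are $\Theta(n)$ summands with a common fixed law of finite support, and the differences of their values generate a lattice of rank $r$. Consider the coset of this lattice that contains the sum. By the local limit theorem \cite[\S22]{BR}, each of its points within $O(\sqrt n)$ of the mean has probability $\Omega(n^{-r/2})$.

\subsection{Closing the paths}\label{sec:close}
We now prove Lemma \ref{close}. After a random relabelling of $A_k$, we may assume that $\gamma$ is uniformly random and independent of the scheme. Let $\eps=1/(20k)$, and let $d,d'$ be large constants. The constants $K$ do not depend on $d$, but those in $O(\cdot)$ and $\Omega(\cdot)$ may.

\medskip\noindent\textbf{The scheme.} It has three steps.
\begin{enumerate}
\item Give each vertex $d$ half-edges. Draw $M=\lceil(1-\eps/d^2)dN\rceil$ tuples, each time choosing an unused half-edge uniformly in each part. Let $W_j$ be the set of used half-edges in $A_j$, and let $f_v$ be the number of them at $v$. Call $v$ \emph{deficient} if $f_v<(1-\eps)d$, and \emph{normal} otherwise. Each part has at most $N/d^2$ deficient vertices.
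\item For each deficient $v$, draw $40k$ tuples through $v$. Their other entries are uniform among the normal vertices not yet used in this step.
\item For each normal $v$, draw $d'$ tuples through $v$, whose other entries are uniform normal vertices.
\end{enumerate}
A draw in step (1) gives each tuple probability $O(N^{-k})$. In steps (2) and (3) every entry has at least $N/2$ choices. So all loads are $O(N^{1-k})$.

Condition on the sets $W_j$ and on steps (2) and (3). The tuples of step (1) are then given by independent uniform bijections $W_1\to W_j$, $2\le j\le k$.

The degrees $f_v$ are irregular, which would spoil a direct second moment argument. We use the tuples of steps (2) and (3) to compensate, so that every half-edge is equally likely to be needed. Put
\[
\theta=(1-\eps)/d,\qquad r_v=1-\theta f_v .
\]
Then $r_v\in[\eps,2\eps]$ for normal $v$, and $\sum_{v\in A_j}r_v$ does not depend on $j$.

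\begin{lemma}\label{frac}
Whp there are weights $w_e\ge0$ on the tuples of steps (2) and (3) such that $\sum_{e\ni v}w_e=r_v$ for every $v$, and $w_e\le\eps/2$ for the tuples of step (2).
\end{lemma}

\begin{proof}
Give each tuple drawn for a deficient vertex $v$ the weight $r_v/(40k)\le\eps/2$. This leaves a demand $b_v\in[\eps/2,2\eps]$ at each normal vertex, with the same total in every part.

Let $\beta=1/(1000k^2)$. For large $d'$, whp the tuples of step (3) have the following properties, in which all sets consist of normal vertices.
\begin{enumerate}
\item[(a)] If $S_j\subseteq A_j$ and $|S_j|\ge\beta N/8$ for all $j$, then $S_1\times\dots\times S_k$ contains a tuple.
\item[(b)] Let $S\subseteq A_j$ with $1\le|S|\le4\beta N+1$, and let $S'$ be disjoint from $A_j$ with $|S'|\le32k^2|S|$. Then some tuple meets $S$ and avoids $S'$.
\end{enumerate}
Indeed, (a) fails with probability at most $2^{kN}\exp(-d'N(\beta/8)^k)$. For (b), put $x=|S|$ and $y=64k^2x/N\le1/3$. There are at most $(K/y)^{Kx}$ choices of $S$ and $S'$, each of which fails with probability at most $y^{d'x}$. The sum over $x$ is $o(1)$.

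The rest of the argument is in the spirit of \cite{DK}. By Farkas's lemma, it suffices to show that $\sum b_vy_v\ge0$ whenever the real numbers $y_v$ have a nonnegative sum on each tuple of step (3).

Normalize $b$ to a probability measure on the normal vertices of each part. Every vertex then has mass between $1/(4N)$ and $8/N$. Order each part by increasing $y_v$. Let $S_j(u)$ be the shortest initial segment of part $j$ with mass at least $u$, and let $Y_j(u)$ be the value at its last vertex. We have $uN/8\le|S_j(u)|\le4uN+1$, and $S_j(u)$ omits at most $4(1-u)N$ normal vertices of its part. So (a) and (b) give
\begin{align*}
\sum_jY_j(u)&\ge0&&(\beta\le u<1),\\
Y_j(u)+\sum_{i\ne j}Y_i(1-(k-1)u)&\ge0&&(0<u\le\beta,\ j\in[k]).
\end{align*}
Integrate the first inequality over $[\beta,1-(k-1)\beta]$ and the others over $(0,\beta]$, and add. The result is $\sum_j\int_0^1Y_j\ge0$, as required.
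\end{proof}

\noindent\textbf{A random partial solution.}
Fix such weights. Each deficient vertex independently \emph{selects} at most one of its tuples, choosing $e$ with probability $w_e$. Each tuple $e$ of step (3) is independently \emph{active} with probability $2w_e$.

Form a matching $\xi$ as follows. Include all selected tuples. An active tuple meets another active or selected tuple with probability at most $5k\eps<1/2$. If it meets none, include it according to a private coin, whose bias makes $\P(e\in\xi)=w_e$. Then $\xi$ covers each vertex $v$ with probability exactly $r_v$.

Each vertex not covered by $\xi$ colours one of its $f_v$ half-edges red, uniformly at random. (A vertex with $f_v=0$ is always covered.) The other half-edges are blue. Write $\sigma$ for $\xi$ together with this colouring. If the bijections of step (1) preserve the colouring, then $\xi$ and the red tuples form a perfect matching.

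The matching $\xi$ is a function of independent variables, one for each deficient vertex and one for each tuple of step (3). Changing one variable changes at most $K$ tuples of $\xi$. A variable of the second kind affects only the coverage of normal vertices, and it is inactive with probability $1-2w_e$. Also $\sum w_e\le N$.

Every $W_j$ has $N-|\xi|$ red half-edges. This number has mean $\theta M\ge0.95N$, and variance at most $KN$ by the Efron--Stein inequality. Call $\sigma$ \emph{good} if the number is within $K\sqrt N$ of $\theta M$, with $K$ chosen so that this has probability at least $1/2$.

Let $P_\sigma$ be the probability that the bijections preserve $\sigma$, and define
\[
Z=\E_\sigma\big[P_\sigma^{-1}\,\mathbf 1(\sigma\text{ is good, is preserved, and gives a $\gamma$-cyclic matching})\big].
\]
Then $\E Z\ge1/(2N)$, so it suffices to prove that $\E Z^2=O(N^{-2})$.

\medskip\noindent\textbf{The second moment.}
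Let $\tau$ be an independent copy of $\sigma$. Let $X_j$ count the half-edges of $W_j$ that are red in both. By (T1),
\begin{equation}\label{sm1}
\E Z^2=\sum_{x=0}^N\E_{\sigma,\tau}\big[\mathbf 1(\sigma,\tau\text{ good},\ X_1=\dots=X_k=x)\,\Hyp(T)^{1-k}\,\kappa\big].
\end{equation}
Here $T$ is the common table, and $\kappa$ is the probability that both matchings are $\gamma$-cyclic, given that both colourings are preserved.

Put $x_0=\theta^2M\in[N/(2d),N/d]$ and $h(x)=x_0\psi(x/x_0)$. By \eqref{psi},
\begin{equation}\label{hx}
(x-x_0)^2/N\le Kh(x)/\log d .
\end{equation}
Apply \eqref{hyp} with the vector $(\theta,1-\theta)$. The red-red entry contributes $h(x)$. The other three entries have $E_{ij}\ge N/2$ and $|T_{ij}-E_{ij}|\le|x-x_0|+K\sqrt N$. Hence
\begin{equation}\label{low1}
\Hyp(T)\ge\Omega(N^{-1/2})\exp\big(-h(x)-K(x-x_0)^2/N\big).
\end{equation}

Let $\zeta=x/x_0-1\in[-1,2d]$. Let $Y$ be the sum of $1/f_v$ over the vertices covered by neither of the two partial matchings. Then $\E Y=\sum_v\theta^2f_v=kx_0$. Given the partial matchings, $\sum X_j$ is a sum of independent indicators with mean $Y$. Therefore
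\[
\E(1+\zeta)^{\sum X_j}\le\E e^{\zeta Y}\le\exp(kx_0\zeta+K\zeta^2N/d^2).
\]
For the last inequality, expose the independent variables one at a time. A variable from step (3) gives a martingale increment of size at most $K/d$ and variance at most $Kw_e/d^2$. The at most $2kN/d^2$ other variables give increments of size at most $K$, to which Hoeffding's lemma applies. Markov's inequality now gives
\begin{equation}\label{up1}
\P(X_1=\dots=X_k=x)\le\exp\big(-kh(x)+K(x-x_0)^2/N\big).
\end{equation}
For large $d$, \eqref{hx}--\eqref{up1} bound the $x$th term of \eqref{sm1} by $N^{O(1)}e^{-h(x)/2}$. So the terms with $x\notin[x_0/2,2x_0]$ are exponentially small.

Let $x\in[x_0/2,2x_0]$. If $\sigma$ and $\tau$ are good, then each part has at least $0.8N$ normal vertices that are covered by neither partial matching. This has two consequences.

First, tilt the conditional law of the indicators by $(1+\zeta)^{\sum X_j}$. They remain independent, and $\Omega(N)$ of them in each part have probabilities bounded away from $0$ and $1$. By (T5)(a), the bound \eqref{up1} gains a factor $O(N^{-k/2})$ on good pairs.

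Second, at least $N/2$ vertices of $A_1$ have different red half-edges in $\sigma$ and $\tau$. These two half-edges are matched independently, within colour classes of size at least $N/2$. They therefore lead to the same vertex of $A_k$ with probability at most $2/N$. By Markov's inequality, the two bijections $A_1\to A_k$ differ at $N/4$ or more points, except with probability $O(1/N)$. With (T2), this gives $\kappa=O(N^{-2})$.

The remaining terms of \eqref{sm1} thus sum to at most
\[
O(N^{-2})\sum_xN^{-1/2}e^{-h(x)/2}=O(N^{-2}).
\]
Hence $\P(Z>0)\ge(\E Z)^2/\E Z^2=\Omega(1)$, which proves Lemma \ref{close}. \qed

\subsection{Absorbing the leftover}\label{sec:absorb}
We now prove Lemma \ref{absorb}. In a directed loose cycle, each edge has a \emph{tail}, a \emph{head} and $k-2$ \emph{inner} vertices. We call these \emph{roles}. We take $s_0=a+s$, where $a$ and then $s$ are large constants. The first $a$ bundles serve to fix the roles, and the other $s$ supply the randomness.

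\medskip\noindent\textbf{Step 1: roles.}
Let $L$ be the union of $L_0$ and the first $a$ bundles. It has $t_Lm$ edges, where $t_L=a(k-1)+1$. Put $\lambda_v=d_L(v)-t_L$. We claim that whp we can assign roles in $L$ so that each $v$ is a tail $\lambda_v$ times, a head $\lambda_v$ times, and inner $t_L-\lambda_v$ times.

Listing the vertices along one cycle of a bundle gives a uniformly random Hamilton cycle of $K_n$. By Friedman's theorem \cite{Fr}, whp the union of $a$ independent such cycles has second eigenvalue at most $2\sqrt{2a-1}+1$. Let $\partial S$ be the number of edges of $L$ that meet both $S$ and its complement. For large $a$ it follows that
\[
\partial S\ge\frac a{2k}\min\{|S|,n-|S|\}\qquad\text{for all }S\subseteq[n].
\]

We want each edge to choose two of its vertices so that $v$ is chosen $2\lambda_v$ times. Since $\sum2\lambda_v=2|L|$, the max-flow min-cut theorem reduces this to
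\[
\sum_{v\in S}2\lambda_v\le\sum_{e\in L}\min\{2,|e\cap S|\}\qquad\text{for all }S.
\]
The right side is at least $\frac2k\sum_{v\in S}d_L(v)+\frac1k\partial S$. The numbers
\[
2\lambda_v-\tfrac2kd_L(v)=(2-\tfrac2k)d_{L_0}(v)-2
\]
have absolute value at most $6k$ and sum to zero. So the inequality holds once $a\ge12k^3$. The chosen pairs form a multigraph with even degrees, and an Eulerian orientation of it proves the claim.

\medskip\noindent\textbf{Step 2: a random colouring.}
Fix $L$ and its roles. From now on $K$ may depend on $a$ but not on $s$, while $O(\cdot)$ and $\Omega(\cdot)$ may depend on $s$. All estimates are uniform in $L$. Put $B=(k-1)s$ and $t=t_L+B$, so that $s\ge t/k$.

Expose the partitions of the other $s$ bundles. Their common refinement has $(k-1)^s$ \emph{cells}. Whp every cell has $\Omega(n)$ vertices, and we fix such partitions.

Call the $B$ cycles of these bundles \emph{blocks}. Block $b$ has \emph{sides} $W_{b,1},\dots,W_{b,k}$, where $W_{b,j}$ is a copy of the class that fills position $j$. The elements of the sides are called half-edges. The edges of the block are given by bijections $\phi_{b,j}:W_{b,1}\to W_{b,j}$. Until the end of the proof we take all these bijections to be uniform, without conditioning $\phi_{b,k}$ to be cyclic.

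Declare the half-edges in position $1$ to be tails, those in position $2$ to be heads, and the rest to be inner. Each vertex has $s$ tails, $s$ heads and $(k-2)s$ inner half-edges. The new cycles will thus be linked through the maps $\phi_{b,2}$, while the old ones are linked through the maps $\phi_{b,k}$.

We first colour $L$ with $[t]$. Split $L$ into $K$ matchings and go through them in order. Each edge has a private uniformly random ordering of $[t]$, and takes the first colour not yet used on an edge that meets it. Call the result $\chi$.

We then colour the half-edges, independently at each vertex $v$. Let $I$ and $J$ be the sets of colours of the edges of $L$ in which $v$ is the head and the tail, respectively. Choose a uniformly random set $S_0$ of $s-\lambda_v$ colours that $v$ does not see on $L$. Give the tails at $v$ the colours $S_0\cup I$, and the heads the colours $S_0\cup J$. Give the inner half-edges the $(k-2)s$ colours that do not yet appear at $v$. In each case use a uniformly random bijection.

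Write $\sigma$ for the whole colouring. At every vertex, each colour appears either once as inner, or once as a tail and once as a head. If all the $\phi_{b,j}$ preserve $\sigma$, then each colour therefore defines a permutation, from tails to heads. If also all the $\phi_{b,k}$ and all these $t$ permutations are cyclic, we say that $\sigma$ \emph{succeeds}. Its colour classes are then the required decomposition.

The law of $\sigma$ is invariant under permutations of the colours. The colours at a vertex depend only on random choices within distance $K$ in $L$. So $[n]$ splits into $K$ sets, within each of which the colourings at the vertices are independent. Sums of bounded functions of these local colourings therefore have variance $O(n)$, and satisfy Hoeffding's inequality up to constants.

For a half-edge $h$ at $v$, let $S_h$ be the set of colours of the half-edges at $v$ with the same role as $h$. It is a uniformly random subset of $[t]$ of size $s$ or $(k-2)s$. Put
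\[
z_h=\mathbf 1_{S_h}/|S_h|-\mathbf 1/t\in\mathbb R^t .
\]
Then $\E z_h=0$ and $\E z_hz_h^{\mathsf T}\preceq kt^{-2}\,\mathrm{Id}$. Moreover, for any vectors $w_h\in\mathbb R^t$,
\begin{equation}\label{subg}
\E\exp\Big(\sum_hz_h^{\mathsf T}w_h\Big)\le\exp\Big(\frac{K_1}t\sum_h\|w_h\|^2\Big),
\end{equation}
where $K_1$ does not depend on $s$.

To prove \eqref{subg}, note that a uniform subset $S$ of fixed size satisfies
\[
\E\exp\big((\mathbf 1_S-\E\mathbf 1_S)^{\mathsf T}w\big)\le e^{\|w\|^2/4}.
\]
This follows from negative association and Hoeffding's lemma, after separating the positive and negative coordinates of $w$ by Cauchy--Schwarz. For a given vertex and role, the relevant vector is the average of the corresponding $w_h$. Its squared norm is at most $(k/t)\sum\|w_h\|^2$. H\"older's inequality over $3K$ independent families now gives \eqref{subg}.

\medskip\noindent\textbf{Step 3: the first moment.}
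Let $L_c$ be the set of edges of $L$ with colour $c$. Call $\chi$ \emph{typical} if the following hold.
\begin{itemize}
\item $|L_c|=t_Lm/t+O(\sqrt n)$ for every $c$.
\item Given $\chi$, the expected number of half-edges of each colour on each side is $m/t+O(\sqrt n)$.
\item For every cell and any two colours, at least two thirds of the vertices of the cell see neither colour on $L$.
\end{itemize}
With suitable constants, $\chi$ is typical with probability at least $1/2$, by Chebyshev's inequality. For each typical $\chi$, fix integers $y_{b,c}=m/t+O(\sqrt n)$ with
\[
\sum_cy_{b,c}=m,\qquad\sum_by_{b,c}=m-|L_c| .
\]
Call $\sigma$ \emph{good} if $\chi$ is typical and the following hold.
\begin{enumerate}
\item[(G1)] Each side of block $b$ has exactly $y_{b,c}$ half-edges of colour $c$, for all $b,c$.
\item[(G2)] On each side $W$ we have $\sum_{h\in W}z_hz_h^{\mathsf T}\preceq2kmt^{-2}\,\mathrm{Id}$.
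\item[(G3)] For blocks $b,b'$ from different bundles and each colour $c$, there are $\Omega(n)$ vertices with colour $c$ in both $W_{b,2}$ and $W_{b',1}$. For each block $b$ and colours $c\ne c'$, there are $\Omega(n)$ vertices with colour $c$ in $W_{b,k}$ and colour $c'$ in $W_{b,1}$.
\end{enumerate}
Conditions (G2) and (G3) fail with probability $e^{-\Omega(n)}$.

For (G1), consider the vector of colour counts on all sides. Let $\Gamma$ be the lattice of integer vectors, indexed by sides and colours, with two properties. The sum on each side is zero. For each colour, the total over tail sides equals the total over head sides, and is minus the total over inner sides. Let $r$ be the rank of $\Gamma$. Given $\chi$, all possible count vectors and the target in (G1) lie in one coset of $\Gamma$.

The lattice $\Gamma$ is generated by two kinds of move at a single vertex. The first exchanges the colours of two half-edges with the same role. The second exchanges a colour of $S_0$ with an inner colour. Indeed, any two sides from different bundles share a cell, so moves of the first kind reduce any element of $\Gamma$ to one supported on a single side of each role. Moves of the second kind then reduce it to zero. If $\chi$ is typical, each move is available at $\Omega(n)$ vertices.

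Given $\chi$, the vertices are coloured independently, according to boundedly many laws. Form $\Omega(n)$ disjoint packets, each containing one vertex for each law that occurs $\Omega(n)$ times. The packets contribute identically distributed vectors whose differences generate $\Gamma$. The other vertices contribute a vector within $O(\sqrt n)$ of its mean with probability at least $1/2$. By (T5)(b),
\[
\P(\sigma\text{ is good})=\Omega(n^{-r/2}).
\]

Let $P_\sigma$ be the probability that all the bijections preserve $\sigma$, and put
\[
Z=\E_\sigma\big[P_\sigma^{-1}\,\mathbf 1(\sigma\text{ is good and succeeds})\big].
\]
Given that a good $\sigma$ is preserved, the bijections are independent and uniform on the colour classes. We apply (T3) to two kinds of digraph.

For the map $\phi_{b,k}$, the nodes are the colours. Each vertex of the class in positions $1$ and $k$ is an arc from its colour in $W_{b,k}$ to its colour in $W_{b,1}$.

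For the permutation of colour $c$, the nodes are the blocks. A head of colour $c$ in block $b$ leads to a tail of colour $c$ in some block $b'$, either at the same vertex or across one edge of $L_c$. This gives an arc from $b$ to $b'$.

By (G3), each of these $B+t$ permutations is cyclic with probability $\Omega(1/n)$. The events are independent, so
\begin{equation}\label{first}
\E Z=\Omega(n^{-r/2-t-B}).
\end{equation}

\medskip\noindent\textbf{Step 4: pairs of colourings.}
Let $\tau$ be an independent copy of $\sigma$, with associated objects $\chi'$, $y'$ and $z'_h$. Good colourings $\sigma,\tau$ can both be preserved only if, for each $b$, all sides of block $b$ have the same table $T_b$.

For each typical pair $\chi,\chi'$, fix integer matrices $T_b^0$ with margins $(y_{b,c})_c$ and $(y'_{b,c})_c$, and with entries $m/t^2+O(\sqrt n)$. The matrices $\Delta_b=T_b-T_b^0$ have zero margins, so $\Delta=(\Delta_b)_b$ ranges over a lattice of rank $B(t-1)^2$. Let $\mathcal A_\Delta$ be the event that $\sigma,\tau$ are good and have such common tables with the given $\Delta$. By (T1),
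\begin{equation}\label{sm2}
\E Z^2=\sum_\Delta\E_{\sigma,\tau}\Big[\mathbf 1_{\mathcal A_\Delta}\,\kappa\prod_b\Hyp(T_b)^{1-k}\Big],
\end{equation}
where $\kappa$ is the probability that both colourings succeed, given that both are preserved. In this step we prove that
\begin{equation}\label{key}
\E_{\sigma,\tau}\Big[\mathbf 1_{\mathcal A_\Delta}\prod_b\Hyp(T_b)^{1-k}\Big]=O\big(n^{-r-B(t-1)^2/2}\big)\,e^{-\Omega(\|\Delta\|^2/n)}.
\end{equation}
Matrix norms are Frobenius norms. We may assume that $\mathcal A_\Delta$ is nonempty.

Let $\eps=1/(20k)$ and $\theta=1-\eps$. Put $G_b=\theta t^2\Delta_b/m$ and $g_b=1+G_b$, where $1$ is added to every entry. The entries of $g_b$ lie in $[\eps/2,3t]$. Writing $b(h)$ for the block of a half-edge $h$, define
\[
\Psi=\prod_hg_{b(h)}(\sigma_h,\tau_h)^\theta\,\exp\Big(-\frac{K_1}t\|G_{b(h)}z'_h\|^2\Big).
\]

\emph{The mean of $\Psi$.} Condition on $\chi$, $\chi'$ and all the colour sets $S_h$ in both colourings. Apply (T4) to the bijections of $\tau$, and then to those of $\sigma$. Since $G_b$ has zero margins, the conditional mean of $\prod_hg_{b(h)}(\sigma_h,\tau_h)^\theta$ is at most
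\[
\prod_h\big(1+z_h^{\mathsf T}G_{b(h)}z'_h\big)^\theta\le\exp\Big(\theta\sum_hz_h^{\mathsf T}G_{b(h)}z'_h\Big).
\]
Averaging over $\sigma$ with \eqref{subg} gives $\E\Psi\le1$.

\emph{The value of $\Psi$ on $\mathcal A_\Delta$.} Let $\rho_b=t^2T_b/m$, whose entries lie in $[0,2t]$. Write $\langle\cdot\rangle$ for the average of the entries of a matrix, and apply functions to matrices entrywise. With the uniform vector in \eqref{hyp}, we have
\[
D_b:=D(T_b)=m\langle\psi(\rho_b)\rangle=m\langle\rho_b\log\rho_b\rangle .
\]
Write $g_b=\bar g_b+F_b$, where $\bar g_b=\eps+\theta\rho_b$. Then $F_b$ has entries $O(n^{-1/2})$, and $\langle F_b\rangle=0$. By concavity, $\log\bar g_b\ge\theta\log\rho_b$. Also $|\rho_b/\bar g_b-1|\le|\rho_b-1|$. Expanding the logarithm around $\bar g_b$ and using \eqref{psi}, we obtain
\[
m\langle\rho_b\log g_b\rangle\ge\theta D_b-O(\sqrt{D_b})-O(1)\ge(1-2\eps)D_b-O(1).
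\]
By \eqref{psi} again,
\[
m\|G_b\|^2\le2m\|\rho_b-1\|^2+O(1)\le Kt^3D_b/\log t+O(1).
\]
By (G2) for $\tau$, each side of block $b$ satisfies $\sum_h\|G_bz'_h\|^2\le2kmt^{-2}\|G_b\|^2$. For large $s$, these three bounds give
\[
\log\Psi\ge\Big(k\theta(1-2\eps)-\frac K{\log t}\Big)\sum_bD_b-O(1)\ge\Big(k-\frac12\Big)\sum_bD_b-O(1).
\]
Finally, $\sum D_b\ge\Omega(\|\Delta\|^2/n)-O(1)$. So \eqref{hyp} shows that on $\mathcal A_\Delta$,
\begin{equation}\label{dom}
\prod_b\Hyp(T_b)^{1-k}\le O\big(n^{(k-1)B(t-1)^2/2}\big)\,e^{-\Omega(\|\Delta\|^2/n)}\,\Psi .
\end{equation}

\emph{A local estimate.} Fix typical $\chi,\chi'$, and tilt the law of $(\sigma,\tau)$ by $\Psi$. The vertices remain independent, and every possible pair of colourings at a vertex keeps probability $\Omega(1)$. The event $\mathcal A_\Delta$ prescribes the tables of all $kB$ sides.

We claim that the changes to these tables that are available at $\Omega(n)$ vertices span a space of dimension at least $2r+kB(t-1)^2$. The moves of Step 3, applied to $\sigma$ or to $\tau$, change the margins in $2r$ independent directions.

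Next, fix a side $W$ and colours $i\ne i'$ and $j\ne j'$. By typicality, $\Omega(n)$ vertices of $W$ see neither $i$ nor $i'$ in $\chi$, and neither $j$ nor $j'$ in $\chi'$. At such a vertex take $h\in W$ and two other half-edges $h',h''$ with the same role. Exchange the colours $i,i'$ of $\sigma$ on $h,h'$, and exchange the colours $j,j'$ of $\tau$ on $h,h''$. The alternating sum of the four resulting lists of tables is $(e_i-e_{i'})(e_j-e_{j'})^{\mathsf T}$ on $W$ and zero on every other side. These matrices span all matrices with zero margins, which proves the claim.

By (T5)(a), the tilted probability of $\mathcal A_\Delta$ is $O(n^{-r-kB(t-1)^2/2})$. Averaging over $\chi,\chi'$ and using $\E\Psi\le1$, we get
\[
\E[\Psi\mathbf 1_{\mathcal A_\Delta}]=O\big(n^{-r-kB(t-1)^2/2}\big).
\]
Together with \eqref{dom}, this proves \eqref{key}.

\medskip\noindent\textbf{Step 5: connectivity of pairs.}
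Say that a half-edge of block $b$ has \emph{class} $(b,i,j)$ if it has colour $i$ in $\sigma$ and colour $j$ in $\tau$. Fix blocks $b_0,b_1,b_2$ from different bundles. Except with probability $e^{-\Omega(n)}$, there are disjoint sets $U_0,U_1,U_2$ of $\Omega(n)$ vertices such that:
\begin{itemize}
\item each vertex of $U_0$ has a head of class $(b_0,1,1)$, and tails of classes $(b_1,1,2)$ and $(b_2,2,1)$;
\item each vertex of $U_1$ has a head of class $(b_1,1,2)$ and a tail of class $(b_0,1,1)$;
\item each vertex of $U_2$ has a head of class $(b_2,2,1)$ and a tail of class $(b_0,1,1)$.
\end{itemize}

Let $\delta>0$ be a small constant. By \eqref{key}, the terms of \eqref{sm2} with $\|\Delta\|\ge\delta n$ are exponentially small. For the other terms, \eqref{psi} and \eqref{hyp} give $\prod\Hyp(T_b)^{1-k}\le n^{O(1)}e^{O(\delta^2n)}$. So pairs without the sets $U_i$ also contribute an exponentially small amount. We may thus assume that the sets exist and that all entries of all $T_b$ are $\Omega(n)$.

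Given that both colourings are preserved, the bijections are independent and uniform on the classes. If all of a permutation is known except for a uniform bijection between two sets of size $N$, then it is cyclic with probability at most $1/N$. In particular, each $\phi_{b,k}$ is cyclic with probability $O(1/n)$.

Expose the maps $\phi_{b,2}$ on all classes except those of the form $(b_0,i,1)$ or $(b_0,1,j)$. By hypergeometric tail bounds, except with probability $e^{-\Omega(n)}$ there are $\Omega(n)$ vertices of $U_0$ whose two specified tails are matched into $U_1$ and $U_2$, respectively.

Next expose the classes $(b_0,i,1)$ for $i\ge2$. Each of them completes colour $i$ of $\sigma$, which becomes cyclic with conditional probability $O(1/n)$. In the same way, the classes $(b_0,1,j)$ for $j\ge2$ complete the colours $j\ge2$ of $\tau$.

Only the class $(b_0,1,1)$ remains. The paths of colour $1$ in $\sigma$ and in $\tau$ define two bijections from its heads to its tails. At the $\Omega(n)$ vertices found above, the first leads into $U_1$ and the second into $U_2$. By (T2), both colours become cyclic with probability $O(n^{-2})$. Altogether, $\kappa=O(n^{-B-2t})$.

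Summing \eqref{key} over $\Delta$ now gives $\E Z^2=O(n^{-r-2t-B})$. With \eqref{first}, this yields $\P(Z>0)=\Omega(n^{-B})$. The event $Z>0$ implies that all the $\phi_{b,k}$ are cyclic, which has probability $m^{-B}$. Conditioning on the latter event restores the law of the bundles, and gives $Z>0$ with probability $\Omega(1)$. This proves Lemma \ref{absorb}. \qed

\section{Proof of Theorem \ref{ell}}

\subsection{Outline}
Now put $u=k-\ell$ and $m=n/u$. Number the places on the circle $1,\dots,n$, and call the $m$ intervals of length $k$ starting at $1,u+1,2u+1,\dots$ \emph{windows}. A bijection $\pi$ from places to vertices gives a type-$\ell$ Hamilton cycle.

Fix a small $\eps>0$, and let $A$ be a large constant. The constants $K$ do not depend on $A$. Choose $N=n/(A\log n)+O(1)$ so that a window ends at place $n-N$. A window is \emph{early} if it lies within the first $n-N$ places, and \emph{late} otherwise. We first assume that
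\[
p_0\le p\le2p_0,\qquad p_0=A\log^2n/N^u,
\]
and find $t=\lfloor(1-2\eps)\binom nkp/m\rfloor$ cycles.

The early edges are found by online sprinkling. For the late edges we use the following theorem. A random set $\mathcal C$ is \emph{$q$-spread} if $\P(S\subseteq\mathcal C)\le q^{|S|}$ for every set $S$.

\begin{theorem}[\cite{FKNP}]\label{spread}
There is an absolute constant $K_0$ such that the following holds. Let $\mathcal C$ be a $q$-spread random subset of a finite set $X$, always of size at most $h$. Keep each element of $X$ independently with probability at least $K_0q\log h$. Then the resulting set contains a possible value of $\mathcal C$ with probability tending to one as $h\to\infty$.
\end{theorem}

\subsection{The algorithm}
Call a $k$-uniform hypergraph \emph{sparse} if each $\ell$-set lies in at most $\log^{k+1}n$ of its edges.

\begin{lemma}\label{avoid}
Let $F$ be sparse. Fix $\pi$ on an initial interval of places, possibly empty, leaving $x\ge N$ places free. Then $\pi$ can be extended so that no window containing a free place is mapped to an edge of $F$. A uniformly random such extension takes any $j$ prescribed values with probability at most $(1+o(1))^j/(x)_j$.
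\end{lemma}

\begin{proof}
A bad event prescribes the free places of one window so as to create an edge of $F$. Every $(k-1)$-set lies in at most $\log^{k+1}n$ edges of $F$, and only $O(1)$ windows have exactly one free place. So the bad events that involve a given place, or a given value, have total probability $O(\log^{k+1}n/x)=o(1)$.

Apply the local lemma for random bijections \cite{LS}, giving each bad event a weight equal to twice its probability. This shows that an extension exists. Its proof also shows (compare \cite{HSS}) that avoiding the bad events multiplies the probability of prescribed values by at most $\prod(1-\text{weight})^{-1}$. The product is over the bad events that share a place or a value with them, and is $(1+o(1))^j$.
\end{proof}

In both phases below, $F$ is the set of all edges used so far. If $F$ ceases to be sparse, we stop and produce no more edges.

\medskip\noindent\textbf{Generating the paths.}
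For $i=1,\dots,t$, sample $\pi_i$ from Lemma \ref{avoid} with no fixed places, and keep only its first $n-N$ values. Reveal these one window at a time, using the pointers of Section \ref{sec:alg}, now with one Poisson process for each $k$-set. Let $U_i$ be the set of the $N$ unused vertices.

\medskip\noindent\textbf{Closing the paths.}
For $i=1,\dots,t$, complete $\pi_i$ by Lemma \ref{avoid}, and let $C_i$ be the set of its late edges. This phase exposes nothing in the random hypergraph. It only defines the random set $\bigcup C_i$ to which we shall apply Theorem \ref{spread}.

\subsection{Properties of the algorithm}
Fix a $k$-set $e$. Given the previous paths, $e$ is an edge of the $i$th path with probability at most $(1+o(1))m/\binom nk$. This also bounds the expected distance moved by its pointer during that path.

After the first window, $e$ can be a candidate for the next edge at most once, since a candidate contains exactly $\ell$ revealed vertices. Lemma \ref{avoid}, applied to the revealed interval, therefore bounds the load on $e$ from one path by $KN^{-u}$. Since $p\ge A\log^2n/N^u$, Bernstein's inequality for martingales shows that whp no pointer passes $(1-\eps)p$.

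Let $H_1$ consist of the $k$-sets with a point in $[0,(1-\eps)p]$, and let $H_2$ be an independent copy of $H^k_{n,\eps p}$. Then whp $H_1$ contains all the paths, and $H_1\cup H_2$ can be coupled inside $H^k_{n,p}$.

Each path has at most $k$ edges through a given $\ell$-set, and the conditional means of these numbers sum to $O(n^up)=O(\log^kn)$. So whp every $\ell$-set lies in $O(\log^kn)$ early edges, and the first phase does not stop.

Let $w$ be a late window with $f(w)$ free places, so that $f(w)\ge u$. An ordering of $e$ \emph{fits} $(i,w)$ if it agrees with $\pi_i$ on the fixed places of $w$ and its other entries lie in $U_i$. Put
\[
\nu_i(e)=\sum_{w\text{ late}}N^{-f(w)}\cdot\#\{\text{orderings of }e\text{ that fit }(i,w)\}.
\]
Only $O(1)$ late windows have $f(w)<k$, so $\nu_i(e)\le KN^{-u}$. By Lemma \ref{avoid}, the mean of $\nu_i(e)$ given the previous paths is at most $KN/n^k$. Since $tN/n^k\le K\log n/N^u$, whp
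\begin{equation}\label{nu}
\sum_i\nu_i(e)\le K\log n/N^u\qquad\text{for every }e.
\end{equation}
Fix paths with all these properties.

In the second phase, any $j$ prescribed values of $\pi_i$ have conditional probability at most $(3/N)^j$. Hence $e\in C_i$ has conditional probability at most $3^k\nu_i(e)$. Each $C_i$ has at most $k$ edges through a given $\ell$-set. By \eqref{nu} and Chernoff's bound, whp the second phase does not stop, and $S=\bigcup C_i$ has the following property for a suitable $K_2=K_2(k)$.
\begin{enumerate}
\item[($*$)] For every $i$ and every $\ell$-set $R$, at most $K_2\log n$ edges $e\in S$ satisfy $R\subseteq e\subseteq R\cup U_i$.
\end{enumerate}
Let $\mathcal E$ be the event that both of these hold.

\begin{lemma}
Conditioned on $\mathcal E$, the set $\bigcup C_i$ is $(K\log n/N^u)$-spread.
\end{lemma}

\begin{proof}
We need only consider nonempty sets $S$ that satisfy ($*$). Let $z=cN^u/\log n$, where $c=c(k)>0$ is small. We claim that, given the earlier completions,
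\begin{equation}\label{mgf}
\E z^{|S\cap C_i|}\le\exp\Big(Kz\sum_{e\in S}\nu_i(e)\Big).
\end{equation}

The left side is at most the sum, over all sets $J$ of late windows, of $z^{|J|}$ times the probability that every window of $J$ is mapped into $S$. Split $J$ into \emph{runs}, meaning maximal chains of overlapping windows. Consider a run together with a consistent assignment of fitting ordered edges of $S$ to its windows. If it has $a$ windows and covers $j$ free places, give it weight $z^a(3/N)^j$. Different runs of $J$ cover disjoint places. So the left side of \eqref{mgf} is at most the exponential of the total weight of all assigned runs.

Build a run one window at a time. Start from the left, unless the run meets the fixed places only at its right end, in which case start from the right. The first window contributes total weight at most $3^kz\sum_{e\in S}\nu_i(e)$.

Suppose that the next window overlaps the previous one in $j\le\ell$ places, and that its other $k-j$ places are free. By ($*$), there are at most $k!\,N^{\ell-j}K_2\log n$ ways to assign it. Summing over $j$, this step multiplies the total weight by at most $Kz\log n/N^u\le1/4$.

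This covers all steps, except in runs that meet the fixed places at both ends. Such a run has at least $N/k$ windows and at most $k$ exceptional steps, each costing a factor $n^{O(1)}$. These factors are outweighed by the factors $1/4$ from the other steps. Summing a geometric series proves \eqref{mgf}.

By \eqref{nu} and \eqref{mgf},
\[
\P\Big(S\subseteq\bigcup C_i\Big)\le z^{-|S|}\,\E z^{\sum_i|S\cap C_i|}\le(K/z)^{|S|}.
\]
Since $\P(\mathcal E)\ge1/2$, the lemma follows.
\end{proof}

We have $\eps p\ge\eps A\log^2n/N^u$ and $|\bigcup C_i|\le n^k$. For large $A$, Theorem \ref{spread} shows that whp $H_2$ contains a value of $\bigcup C_i$ that arises on $\mathcal E$. Together with the paths, it forms $t$ edge-disjoint type-$\ell$ Hamilton cycles.

Finally, let $p\gg\log^{u+2}n/n^u$ be arbitrary, so that $p\ge p_0$ for large $n$. As in \cite{FLMN}, assign the edges independently to $\lfloor p/p_0\rfloor$ parts. Each part is a binomial random hypergraph with edge probability in $[p_0,2p_0]$, and so has its packing with probability $1-o(1)$. By Markov's inequality, whp all but an $o(1)$ fraction of the parts do. This gives $(1-2\eps-o(1))\binom nkp/m$ cycles. Since $\eps$ was arbitrary, Theorem \ref{ell} follows. \qed

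\end{document}
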